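\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Degenerate equations with local and non-local time derivatives]{H\"older continuity for degenerate and singular parabolic equations with local and non-local time derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $\alpha\in(0,1]$, $p>1$, and $q>0$ for which bounded weak solutions of $\partial_t^\alpha(|u|^{q-1}u)=\Div\ba(t,x,u,Du)$ are H\"older continuous, where $\ba$ has $p$-Laplace structure and is only measurable in $(t,x)$. For $\alpha<1$ there is no restriction on the exponents, so the time fractional $p$-Laplace, porous medium, and fast diffusion equations are all covered. For $\alpha=1$, H\"older continuity holds outside an explicit range of exponents. Throughout that range we construct bounded discontinuous solutions.
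\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the interior regularity of bounded solutions to the doubly nonlinear equation
\begin{equation}\label{eq:loc}
\partial_t\beta(u)=\Div\ba(t,x,u,Du)+f
\end{equation}
and to its time fractional counterpart
\begin{equation}\label{eq:non}
\partial_t^\alpha\beta(u)=\Div\ba(t,x,u,Du)+f,
\end{equation}
where $x\in\bR^d$ and $\partial_t^\alpha$ is the Caputo derivative of order $\alpha\in(0,1)$. The field $\ba$ behaves like $|Du|^{p-2}Du$ and is only measurable in $(t,x)$. The main example is $\beta(u)=|u|^{q-1}u$ with $q>0$. It contains the $p$-Laplace equation ($q=1$) and the porous medium and fast diffusion equations ($p=2$).

For linear equations the two time derivatives lead to parallel theories. Dong and Kim \cite{DK21}, continuing \cite{DK19}, obtained weighted mixed-norm estimates by a single method for all $\alpha\in(0,1]$. Their coefficients are measurable in $t$ and have small mean oscillation in $x$. See \cite{DK20,DR,CR} for related developments. For coefficients measurable in all variables, the De Giorgi--Nash theorem was extended to $\alpha<1$ by Zacher \cite{Z1,Z2}. Space-time non-local operators and more general memory kernels were treated in \cite{ACV1} and \cite{KRZ}.

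Much less is known about \eqref{eq:non} when it degenerates. Boundedness, decay, and existence of weak solutions were studied in \cite{VZ1,VZ2,WWZ}. H\"older estimates were proved in \cite{ACV2,DNA} for porous medium models which are also non-local in space. We are not aware of such an estimate for the time fractional $p$-Laplace or porous medium equation with local diffusion and measurable coefficients.

Equation \eqref{eq:loc} has a longer history. For $q=1$, H\"older continuity is due to DiBenedetto \cite{D86} when $p>2$ and to Chen and DiBenedetto \cite{CD} when $p<2$. Solutions of arbitrary sign were treated for $p=2$ in \cite{L}, for $q=p-1$ in \cite{BDL}, for $p>2$, $q<p-1$ in \cite{BDLS}, and for $p<2$, $q>p-1$ in \cite{LS}. Together these papers cover $(p-2)(q-p+1)\le0$. For the other exponents the equation is degenerate at some values of $u$ and singular at others. The results that we know of there restrict the exponents or the sign of $u$. See \cite{I,BDGLS} and the references therein.

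This leaves the question of which exponents admit a H\"older estimate, and whether the answer depends on $\alpha$. We answer it completely. If $\alpha<1$, bounded weak solutions are H\"older continuous for all $p>1$ and $q>0$, and more generally whenever $d\beta$ is a doubling measure. If $\alpha=1$, they are H\"older continuous unless
\begin{equation}\label{eq:range}
2<p<d,\quad q>\frac{d(p-1)}{d-p},\qquad\text{or}\qquad 1<p<\frac{2d}{d+1},\quad q<p-1.
\end{equation}
For every pair in \eqref{eq:range}, continuity fails. It can fail even with constant coefficients: the function
$$
u(t,x)=\Big(1+\frac{4|x|^3}{3|t|}\Big)^{-1/6}\ \text{ for }t<0,\qquad u(t,x)=0\ \text{ for }t\ge0,
$$
is a bounded weak solution of $\partial_t(u^{14})=\Div(|Du|Du)$ in $\bR\times\bR^4$, and it is discontinuous at the origin. Thus the parallel between the two time derivatives ends with degenerate equations, and it is the equation with memory that is more regular.

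The reason is as follows. In the example, a bump of fixed height shrinks to a point and disappears. When $\alpha<1$, the bump remains in the equation as a positive source at all later times. We choose the cylinder so that this source dominates the other terms at levels near the infimum of the solution. It then yields positivity first on a whole ball at some earlier time, and next at the top of the cylinder. This argument does not distinguish degenerate from singular equations. When $\alpha=1$, the substitute is a lower bound for the mass of the solution, which is available up to and including the exponent $d(p-1)/(d-p)$.

Several ingredients come from earlier work. We use De Giorgi's iteration, Moser's logarithmic estimate, and DiBenedetto's intrinsic scaling \cite{D93}. As in \cite{DK21}, we work on cylinders that extend infinitely into the past. The regularization in Lemma \ref{lem:conv} is taken from \cite{VZ1,Z1}. The use of a non-local term as a source of positivity appears in \cite{CCV,ACV1}. Lemma \ref{lem:mass} is a variant of the $L_1$ estimates of \cite{DH}, the iteration in Lemma \ref{lem:pos} is adapted from \cite{CD}, and Case 3 of Proposition \ref{prop:loc} follows the alternative of \cite{D86}.

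Section \ref{sec2} contains the notation and the main results. Section \ref{sec3} collects the energy estimates common to both equations. The decay of oscillation is proved for \eqref{eq:loc} in Section \ref{sec4} and for \eqref{eq:non} in Section \ref{sec5}. In Section \ref{sec6} we deduce the H\"older estimates and construct the discontinuous solutions.

\section{Notation and main results}\label{sec2}

Let $B_r$ be the ball of radius $r$ centered at the origin of $\bR^d$, $d\ge1$. The average of $g$ over a set $Q$ is $(g)_Q$. We write
$$
[v<k]_Q=\frac{|\{v<k\}\cap Q|}{|Q|},
$$
and use the same notation for other level sets and for the time slices $v(t)=v(t,\cdot)$. Inequalities between functions are meant almost everywhere. We put
$$
I_S^\alpha g(t)=\frac1{\Gamma(\alpha)}\int_S^t(t-s)^{\alpha-1}g(s)\,ds,
$$
and let $I_S^0$ be the identity. We set $\partial_t^1=\partial_t$ and, for $\alpha\in(0,1)$,
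$$
\partial_t^\alpha w(t)=c_\alpha\int_{-\infty}^t\frac{w(t)-w(s)}{(t-s)^{1+\alpha}}\,ds,\qquad c_\alpha=\frac{\alpha}{\Gamma(1-\alpha)}.
$$
For bounded measurable $w$ this is defined by duality as a distribution. If $w=w_0$ for $t\le0$, it is the Caputo derivative $\partial_tI_0^{1-\alpha}(w-w_0)$.

Let $p\in(1,\infty)$, $\delta\in(0,1]$, and let $\Omega\subset\bR^d$ be open. We assume that $\ba$ is a Carath\'eodory function with
\begin{equation}\label{eq:str}
\ba(t,x,u,\xi)\cdot\xi\ge\delta|\xi|^p,\qquad|\ba(t,x,u,\xi)|\le\delta^{-1}|\xi|^{p-1}.
\end{equation}
Let $J$ be a compact interval and let $\beta$ be continuous and strictly increasing on $J$. A \emph{bounded weak solution} in $(0,T)\times\Omega$ is a measurable function $u:(-\infty,T)\times\Omega\to J$ such that $Du\in L_{p,\mathrm{loc}}((0,T)\times\Omega)$ and the equation holds in the sense of distributions in $(0,T)\times\Omega$. For the Caputo problem, $u$ is extended to $t\le0$ by its initial value. For $\alpha=1$ the values at $t\le0$ play no role.

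Denote by $\beta[J']$ the increment of $\beta$ over an interval $J'$.

\begin{assumption}\label{ass}
There is $K\ge1$ such that, for all intervals $J''\subset J'\subset J$,
$$
K^{-1}\Big(\frac{|J''|}{|J'|}\Big)^{K}\le\frac{\beta[J'']}{\beta[J']}\le K\Big(\frac{|J''|}{|J'|}\Big)^{1/K}.
$$
\end{assumption}

This says that $d\beta$ is a doubling measure on $J$. The function $\beta(u)=|u|^{q-1}u$ satisfies it with $K=K(q)$, because $\beta[J']$ is comparable to $|J'|(\max_{J'}|u|)^{q-1}$.

Our first result concerns the non-local time derivative.

\begin{theorem}\label{thm1}
Let $\alpha\in(0,1)$, $p\in(1,\infty)$, and $f\in L_\infty((0,T)\times\Omega)$. Suppose that \eqref{eq:str} and Assumption \ref{ass} hold. There is $\sigma=\sigma(d,p,\alpha,\delta,K)\in(0,1)$ such that every bounded weak solution of \eqref{eq:non} has a representative satisfying
\begin{equation}\label{eq:holder}
|u(t,x)-u(s,y)|\le N(|t-s|+|x-y|)^\sigma
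\end{equation}
on each compact set $\mathcal D\subset(0,T)\times\Omega$. Here $N$ depends only on $d,p,\alpha,\delta,K$, $|J|$, $\beta[J]$, $\|f\|_{L_\infty}$, and the distance from $\mathcal D$ to the boundary of $(0,T)\times\Omega$.
\end{theorem}

For the local time derivative, set
$$
q_*=\frac{d(p-1)}{d-p}\quad\text{if }p<d,\qquad q_*=\infty\quad\text{if }p\ge d.
$$
Then $q_*>p-1$, and \eqref{eq:range} is equivalent to
\begin{equation}\label{eq:exc}
\min\{1,q\}<p-1\quad\text{and}\quad\max\{1,q\}>q_*.
\end{equation}

\begin{theorem}\label{thm2}
Let $p\in(1,\infty)$, $q\in(0,\infty)$, and $\beta(u)=|u|^{q-1}u$.
\begin{enumerate}
\item[(i)] Suppose that \eqref{eq:exc} fails. If \eqref{eq:str} holds and $f$ is bounded, then every bounded weak solution of \eqref{eq:loc} satisfies \eqref{eq:holder}, with $\sigma=\sigma(d,p,q,\delta)$ and $N$ as above with $q$ in place of $\alpha,K$.
\item[(ii)] Suppose that \eqref{eq:exc} holds. Then there are a measurable function $a$, bounded between two positive constants, and a weak solution $0\le u\le1$ of
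$$
\partial_t(u^q)=\Div\big(a(t,x)|Du|^{p-2}Du\big)\quad\text{in }\bR\times\bR^d
$$
whose essential oscillation on $(-r,0)\times B_r$ equals $1$ for every $r>0$.
\item[(iii)] If $2<p<d$ and $q=\frac{(p-1)(d(p-2)+p)}{(p-2)(d-p)}$, one can take $a\equiv1$ in {\rm(ii)}.
\end{enumerate}
\end{theorem}

The range \eqref{eq:exc} is therefore exact for the class \eqref{eq:str}. We do not determine the exact range for the single equation with $a\equiv1$.

The proofs use $\ba$ only through the vector field $A=\ba(t,x,u,Du)$. We will use the following scaling. Given $J'=[\mu,\mu+\omega]\subset J$ and $r>0$, let
\begin{equation}\label{eq:scale}
\begin{gathered}
s^\alpha=\beta[J']\,\omega^{1-p}r^p,\\
v(t,x)=\frac{u(st,rx)-\mu}{\omega},\qquad b(z)=\frac{\beta(\mu+\omega z)-\beta(\mu)}{\beta[J']}.
\end{gathered}
\end{equation}
Then $v$ solves an equation of the same type with nonlinearity $b$, the same $\delta$ and $K$, and right-hand side $\omega^{1-p}r^pf(st,rx)$.

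\section{Energy estimates}\label{sec3}

In this section $\alpha\in(0,1]$. Let $b$ be an increasing homeomorphism of $[0,1]$ satisfying Assumption \ref{ass}. In particular,
\begin{equation}\label{eq:b}
K^{-1}s^K\le b(s)\le Ks^{1/K}.
\end{equation}
A \emph{normalized solution} in $(-T,0)\times B_R$ is a measurable function $v:(-\infty,0)\times B_R\to[0,1]$ such that, in $(-T,0)\times B_R$, we have $Dv\in L_p$ and
$$
\partial_t^\alpha b(v)=\Div A+f,\qquad A\cdot Dv\ge\delta|Dv|^p,\qquad|A|\le\delta^{-1}|Dv|^{p-1},\qquad|f|\le\eps_*.
$$
The number $\eps_*>0$ will be chosen later. The function $\bar v=1-v$ is also a normalized solution, with $\bar b(s)=1-b(1-s)$. Unless stated otherwise, $N$ depends only on $d,p,\alpha,\delta,K$.

\begin{lemma}\label{lem:conv}
Let $h\ge0$ be nonincreasing and Lipschitz, and put $G(s)=\int_0^sh\,db$. Let $\phi\ge0$ be a Lipschitz function of $x$ vanishing outside $B_R$, and let $S\in[-T,0)$. If $\alpha<1$, take any constant $v_S\in[0,1]$ and put
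$$
g(t,x)=f(t,x)+c_\alpha\int_{-\infty}^S\frac{b(v(s,x))-b(v_S)}{(t-s)^{1+\alpha}}\,ds.
$$
If $\alpha=1$, put $v_S=v(S)$ and $g=f$, and exclude a null set of $S$. Then, for almost every $t\in(S,0)$,
\begin{equation}\label{eq:conv}
\int\big(G(v(t))-G(v_S)\big)\phi\,dx\ge I_S^\alpha F(t),\quad F=\int\big(gh(v)\phi-A\cdot D(h(v)\phi)\big)\,dx.
\end{equation}
In particular, if $\alpha=1$, then $\frac d{dt}\int G(v)\phi\,dx\ge F$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $w=b(v)-b(v_S)$ for $t>S$. Extend $w$, $A$, and $g$ by zero to $t\le S$. If $\alpha<1$, then $|g|\le\eps_*+N(t-S)^{-\alpha}$, and the equation reads $\partial_tI_S^{1-\alpha}w=\Div A+g$ for $t>S$. Since $w$ is bounded, $I_S^{1-\alpha}w\to0$ as $t\downarrow S$. Therefore
$$
w=I_S^\alpha(\Div A+g).
$$
For $\alpha=1$ this holds whenever $S$ is a Lebesgue point of $t\mapsto b(v(t))\in L_1(B_R)$.

Let $\varrho_n$ be the probability density on $(0,\infty)$ with Laplace transform $n/(n+\lambda^\alpha)$, that is, the exponential or Mittag-Leffler density. The $\varrho_n$ form an approximate identity. Taking Laplace transforms shows that $nI_S^\alpha(Y-\varrho_n*Y)=\varrho_n*Y$ for $Y$ vanishing when $t\le S$. Hence
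$$
n(w-\varrho_n*w)=\Div(\varrho_n*A)+\varrho_n*g.
$$
For almost every $t$ we may test this identity with $h(v(t))\phi$. Since $h$ is nonincreasing,
$$
G(z)-G(z')\ge h(z)\big(b(z)-b(z')\big)\quad\text{for all }z,z'.
$$
Let $Y$ be the left-hand side of \eqref{eq:conv}, extended by zero. We obtain $n(Y-\varrho_n*Y)\ge F_n$, where $F_n$ is defined like $F$ with $\varrho_n*A$ and $\varrho_n*g$ in place of $A$ and $g$. Applying $I_S^\alpha$ gives $\varrho_n*Y\ge I_S^\alpha F_n$. Finally, $\varrho_n*Y\to Y$ and $F_n\to F$ in $L_1(S,0)$.
\end{proof}

The next lemma turns information in measure into a pointwise bound.

\begin{lemma}\label{lem:DG}
For each $\Lambda\ge1$ there is $\nu_0=\nu_0(d,p,\alpha,\delta,K,\Lambda)\in(0,1)$ with the following properties. Let $k\in(0,1]$, $Q=(t_0-\tau,t_0)\times B_\rho\subset(-T,0)\times B_R$, and $\theta=b(k)k^{1-p}\rho^p$. Assume that $|f|\le k^{p-1}\rho^{-p}$.
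\begin{enumerate}
\item[(i)] If $\Lambda^{-1}\le\tau^\alpha/\theta\le\Lambda$ and $[v<k]_Q\le\nu_0$, then $v\ge k/2$ in $(t_0-\tau/2,t_0)\times B_{\rho/2}$.
\item[(ii)] If $\alpha=1$, $\tau\le\nu_0\theta$, and $v\ge k$ in $(t_0-\tau,t_1)\times B_\rho$ for some $t_1>t_0-\tau$, then $v\ge k/2$ in $(t_0-\tau,t_0)\times B_{\rho/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By translation and \eqref{eq:scale} we may assume that $t_0=0$, $k=\rho=\theta=1$, and $|f|\le1$. The rescaled $v$ may exceed $1$, but only $v\ge0$ is used. In this proof $N$ also depends on $\Lambda$.

(i) Put
$$
k_j=\tfrac12+2^{-j-1},\qquad a_j(t)=|\{x\in B_{k_j}:v(t,x)<k_j\}|,\qquad y_j=\int_{-k_j\tau}^0a_j\,dt.
$$
Take a cutoff $\zeta$ which equals $1$ in $B_{k_{j+1}}$, vanishes outside $B_{k_j}$, and satisfies $|D\zeta|\le2^{j+2}$. Let $h(s)=(k_j-s)_+$ and $H=G(k_j)-G$. Then $0\le H(s)\le\chi_{s<k_j}$. By Assumption \ref{ass}, $H(s)\ge N^{-j-1}$ for $s\le k_{j+1}$. Young's inequality gives
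$$
-\int A\cdot D(h(v)\zeta^p)\,dx\ge N^{-1}\int|D(h(v)\zeta)|^p\,dx-N2^{jp}a_j,
$$
and Sobolev's inequality gives
$$
\int|D(h(v)\zeta)|^p\,dx\ge N^{-j-1}a_{j+1}^{d/(d+1)}.
$$
We apply Lemma \ref{lem:conv} with $\phi=\zeta^p$. When $\alpha<1$ we choose $v_S=k_j$, so that $H(v_S)=0$ and $g\ge-1-N(t-S)^{-\alpha}$. The result is
\begin{equation}\label{eq:it}
a_{j+1}+I_S^\alpha\big(a_{j+1}^{d/(d+1)}\big)\le N^{j+1}(I_S^\alpha E+E_0)\quad\text{in }(S,0).
\end{equation}
Here $E=(1+(t-S)^{-\alpha})a_j$ and $E_0=0$ if $\alpha<1$, while $E=a_j$ and $E_0=a_j(S)$ if $\alpha=1$. By averaging over $S\in(-k_j\tau,-k_{j+1}\tau)$, we find $S$ in this interval with
$$
\int_S^0E\,dt+E_0\le N2^jy_j.
$$

Fix $m>1$ with $m(1-\alpha)<1$, so that $I_S^\alpha$ maps $L_1(S,0)$ into $L_m(S,0)$. Taking the $L_m$ norm in \eqref{eq:it}, and separately applying $I_S^{1-\alpha}$ to it, we get
$$
\|a_{j+1}\|_{L_m(S,0)}+\int_S^0a_{j+1}^{d/(d+1)}\,dt\le N^{j+1}y_j.
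$$
Define $\vartheta\in(0,1)$ by $\vartheta m+(1-\vartheta)\frac d{d+1}=1$. H\"older's inequality yields
$$
y_{j+1}\le N^{j+1}y_j^{1+\vartheta(m-1)}.
$$
Hence $y_j\to0$ if $y_0$ is small, which proves (i).

(ii) Now let $y_j=\int_{-\tau}^0a_j\,dt$, and use a single $S\in(-\tau,t_1)$ for all $j$. Then $E_0=0$, and the same recursion holds with $N$ independent of $\tau\le1$. Since $y_0\le\nu_0|B_1|$, again $y_j\to0$.
\end{proof}

We turn to the logarithmic estimate. For $0<\eps\le k\le1$, put
\begin{equation}\label{eq:hl}
\begin{gathered}
h(s)=\big((s+\eps)^{1-p}-(k+\eps)^{1-p}\big)_+,\\
\ell(s)=\Big(\log\frac{k+\eps}{s+\eps}\Big)_+,\qquad G(s)=\int_0^sh\,db.
\end{gathered}
\end{equation}
Since $h(s)\le(s+\eps)^{1-p}\chi_{s<k}$, Young's inequality shows that, for any Lipschitz $\zeta\ge0$,
\begin{equation}\label{eq:logpt}
-A\cdot D(h(v)\zeta^p)\ge N^{-1}|D(\ell(v))|^p\zeta^p-N|D\zeta|^p.
\end{equation}
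The contribution of the times before $S$ is the nonnegative function
$$
g_S(t,x)=c_\alpha\int_{-\infty}^S\frac{b(v(s,x))}{(t-s)^{1+\alpha}}\,ds\quad\text{if }\alpha<1,\qquad g_S=0\quad\text{if }\alpha=1.
$$

\begin{lemma}\label{lem:log}
Let $Q=(S,S+\tau)\times B_\rho$, where $(S,S+\tau)\subset(-T,0)$ and $2\rho\le R$. If $|f|\le\eps^{p-1}\rho^{-p}$, then
\begin{equation}\label{eq:log}
\big(|D(\ell(v))|^p+g_Sh(v)\big)_Q\le N\rho^{-p}+N\tau^{-\alpha}G(k).
\end{equation}
If $4\eps<k$, then for almost every $t$ such that $[v(t)\ge k/2]_{B_\rho}\ge\nu>0$,
\begin{equation}\label{eq:poi}
[v(t)<\eps]_{B_\rho}\le\frac{N(d,p,\nu)\rho^p}{\log^p(k/(4\eps))}\big(|D(\ell(v(t)))|^p\big)_{B_\rho}.
\end{equation}
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:conv} with $\phi=\zeta^p$, where $\zeta$ is a cutoff between $B_\rho$ and $B_{2\rho}$. If $\alpha<1$, take $v_S=0$, so that $g=f+g_S$. The left-hand side of \eqref{eq:conv} is at most $G(k)|B_{2\rho}|$. Applying $I_S^{1-\alpha}$, we get
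$$
\int_S^{S+\tau}F\,dt\le N\tau^{1-\alpha}G(k)|B_\rho|.
$$
This and \eqref{eq:logpt} give \eqref{eq:log}. The function $(\ell(v)-\log2)_+$ vanishes where $v\ge k/2$ and is at least $\log(k/(4\eps))$ where $v<\eps$. Thus \eqref{eq:poi} follows from Poincar\'e's inequality.
\end{proof}

Below, each proof uses these lemmas at finitely many levels and radii, all determined by the data. The resulting smallness conditions on $f$ are met by choosing $\eps_*$ last, and we do so without further mention.

\section{Oscillation estimates for equations with local time derivative}\label{sec4}

In this section $\alpha=1$. We say that $b$ has \emph{order} $\gamma>0$ if
\begin{equation}\label{eq:ord}
c_0s^\gamma\le b(s)\le c_0^{-1}s^\gamma\quad\text{for }s\in[\eps_*,1].
\end{equation}
Constants may now depend on $\gamma$ and $c_0$. Because nothing is required for $s<\eps_*$, the results below are stable under small uniform changes of $b$. For $\eps\in[\eps_*,1]$ we have $b(s)\le c_0^{-1}(s+\eps)^\gamma$ on $[0,1]$. Integration by parts then gives, for $\kappa>0$,
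\begin{equation}\label{eq:parts}
\int_0^s(z+\eps)^{-\kappa}\,db(z)\le c_0^{-1}(s+\eps)^{\gamma-\kappa}+c_0^{-1}\kappa\int_0^s(z+\eps)^{\gamma-\kappa-1}\,dz.
\end{equation}

The first lemma says that mass is not lost too quickly. This is where $q_*$ enters.

\begin{lemma}\label{lem:mass}
Let $\gamma>0$ and $\nu\in(0,1)$. There are $R\ge2$, $\tau\in(0,2]$, and $k,\nu_1,\eps_*\in(0,1)$, with $\tau=2$ if $\gamma\le q_*$, such that the following holds. Let $b$ have order $\gamma$ and let $v$ be a normalized solution in $(-T,0)\times B_R$. Then, for almost every $S\in(-T,0)$ with $[v(S)\ge1/2]_{B_1}\ge\nu$,
$$
[v(t)\ge k]_{B_R}\ge\nu_1\quad\text{for almost every }t\in(S,\min\{S+\tau,0\}).
$$
\end{lemma}

\begin{proof}
Let $0<\kappa\le\frac12\min\{\gamma,p-1\}$ and $\eps\in[\eps_*,1]$. In this proof take $h(s)=(s+\eps)^{-\kappa}$ and $G(s)=\int_0^sh\,db$. By $G\ge hb$, \eqref{eq:ord}, and \eqref{eq:parts},
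\begin{equation}\label{eq:G}
(s+\eps)^{\gamma-\kappa}\le NG(s)+N\eps^{\gamma/2},\qquad G(s)\le N(s+\eps)^{\gamma/2},
\end{equation}
where $N$ is independent of $\kappa$ and $\eps$.

Fix $n\ge p$. Let $0\le\zeta\le1$ be Lipschitz, with $\zeta\ge1/5$ in $B_1$ and $\zeta=0$ outside $B_R$. Put $Y=\int G(v)\zeta^n\,dx$. Then $Y(S)\ge\nu/N$, and Lemma \ref{lem:conv} together with Young's inequality gives
\begin{equation}\label{eq:Y}
Y'\ge-N\kappa^{1-p}\int(v+\eps)^{p-1-\kappa}\zeta^{n-p}|D\zeta|^p\,dx-\eps_*\eps^{-\kappa}|B_R|.
\end{equation}
Here $N$ also depends on $n$. By \eqref{eq:G}, it suffices to prove that $Y\ge\nu/N$ on the required time interval, for some fixed $R$ and all small $\eps$. Indeed, we then choose $k$ so that $k^{\gamma/2}|B_R|$ is small compared with $\nu$, and take $\eps\le k$.

If $\gamma>q_*$, fix $\kappa$, $n=p$, $R=2$, and $\zeta$. Then $Y'\ge-N$, and a small $\tau$ suffices.

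If $\gamma\le q_*$, we claim that
\begin{equation}\label{eq:gron}
Y'\ge-NY-o(R)-N|B_R|(\eps^{\gamma/2}+\eps_*\eps^{-\kappa}),
\end{equation}
where $N$ is independent of $R$ and $o(R)\to0$ as $R\to\infty$. Given this, we choose $R$, $\eps$, and $\eps_*$ in that order and apply Gronwall's inequality on an interval of length $2$.

\emph{Case 1: $\gamma\le p-1$.} Fix $\kappa$, and take $n=p$ and $\zeta=(e^{-|x|}-e^{-R})_+$. Then
$$
|D\zeta|^p\le N\zeta^p+Ne^{-pR},\qquad(v+\eps)^{p-1-\kappa}\le N(v+\eps)^{\gamma-\kappa}.
$$
Hence \eqref{eq:G} and \eqref{eq:Y} give \eqref{eq:gron} with $o(R)=NR^de^{-pR}$.

\emph{Case 2: $p-1<\gamma\le q_*$.} For large $R$, take
$$
\kappa=\frac1{\log R},\qquad\zeta=\big(1-\kappa(\log|x|)_+\big)_+,\qquad n=\frac{p\gamma}{\gamma-p+1},\qquad m=\frac{\gamma-\kappa}{\gamma-p+1}.
$$
The number $m$ stays above a constant larger than $1$, and $pm\le n$. By Young's inequality with exponents $m/(m-1)$ and $m$,
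$$
\kappa^{1-p}(v+\eps)^{p-1-\kappa}\zeta^{n-p}|D\zeta|^p\le(v+\eps)^{\gamma-\kappa}\zeta^n+\big(\kappa^{1-p}|D\zeta|^p\big)^m.
$$
The condition $\gamma\le q_*$ means that $n\ge d$. Therefore $pm\ge d-N\kappa$, and
$$
\int\big(\kappa^{1-p}|D\zeta|^p\big)^m\,dx\le N\kappa^m\int_1^Rr^{N\kappa-1}\,dr\le N(\log R)^{1-m}.
$$
The last expression tends to zero, so \eqref{eq:gron} holds again.
\end{proof}

\begin{lemma}\label{lem:pos}
Let $\gamma>0$, $R\ge1$, and $k,\nu_1\in(0,1)$. There is $\tau_0\ge0$, with $\tau_0=0$ if $\gamma\ge p-1$, such that for each $\tau>\tau_0$ there are $\eta,\eps_*>0$ with the following property. If $b$ has order $\gamma$ and a normalized solution in $(-\tau,0)\times B_{2R}$ satisfies
\begin{equation}\label{eq:slice}
[v(t)\ge k]_{B_R}\ge\nu_1\quad\text{for almost every }t\in(-\tau,0),
\end{equation}
then $v\ge\eta$ in $(-\eta,0)\times B_\eta$.
\end{lemma}

\begin{proof}
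We use the functions in \eqref{eq:hl}, and let $N$ depend also on $R$ and $\nu_1$.

\emph{Case 1: $\gamma<p-1$.} By \eqref{eq:parts}, $G(k)\le N\eps^{\gamma-p+1}$. Put $\tau_0=\eps^{\gamma-p+1}R^p$ and $Q=(-\tau_0,0)\times B_R$. Lemma \ref{lem:log} gives
$$
[v<\eps]_Q\le N\log^{-p}(k/(4\eps)).
$$
For small $\eps$ we may apply Lemma \ref{lem:DG}(i) at the level $\eps$, with $\Lambda=c_0^{-1}$.

\emph{Case 2: $\gamma=p-1$.} Now $G(k)\le N(1+|\log\eps|)$. For $Q=(-\tau,0)\times B_R$, Lemma \ref{lem:log} gives
$$
[v<\eps]_Q\le N(1+\tau^{-1})(1+|\log\eps|)\log^{-p}(k/(4\eps)),
$$
which tends to zero with $\eps$. Since $b(\eps)\eps^{1-p}\in[c_0,c_0^{-1}]$, Lemma \ref{lem:DG}(i) applies with $\Lambda$ independent of $\eps$.

\emph{Case 3: $\gamma>p-1$.} Write $\gamma_1=\gamma-p+1$. Let $\nu=2^{-d-1}\nu_0$, where $\nu_0$ corresponds to $\Lambda=c_0^{-1}$. Take a radially nonincreasing cutoff $\zeta$ between $B_R$ and $B_{2R}$, and let $\pi$ be the probability measure proportional to $\zeta^p\,dx$. Condition \eqref{eq:slice} persists when $k$ is decreased, and the constants below are independent of $k$.

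Let $\eps=\lambda k$ with $\lambda\le1/4$. By \eqref{eq:parts} and $G\ge hb$,
\begin{equation}\label{eq:Gfast}
N^{-1}s^{\gamma_1}\le G(s)\le Ns^{\gamma_1}\quad\text{for }s\in[\eps,k].
\end{equation}
By \eqref{eq:slice}, Poincar\'e's inequality applies to $\ell(v(t))$ in each $B_r$ with $R\le r\le2R$. Integrating over the level sets of $\zeta$, we get $\int\ell(v)^p\,d\pi\le N\int|D(\ell(v))|^p\,d\pi$. Hence Lemma \ref{lem:conv} and \eqref{eq:logpt} show that
$$
Z(t)=\int\Big(1-\frac{G(v(t))}{G(k)}\Big)\,d\pi\in[0,1]
$$
satisfies
\begin{equation}\label{eq:Z}
G(k)Z'\le N_1-N_1^{-1}\int\ell(v)^p\,d\pi.
\end{equation}
Choose $\lambda_1\le1/4$ with $N_1^{-1}\nu\log^p(1/(2\lambda_1))\ge N_1+1$. By \eqref{eq:Gfast}, there is $c_1\in(0,1)$ such that $G(\lambda_1k)\ge c_1G(k)$ for all $\lambda\le\lambda_1$. Now fix $\lambda\le\lambda_1$ so small that $G(\lambda k)\le\frac12c_1\nu G(k)$.

Suppose that $y\ge2\nu$ and $\pi(v(t)<k)\le y$ for $t\in(t_1,0)$. We claim that
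\begin{equation}\label{eq:step}
\pi(v(t)<\lambda k)\le y-c_1\nu/2\quad\text{for }t\in(t_1+G(k),0).
\end{equation}
At the times when $\pi(v(t)<\lambda_1k)\le\nu$, we have
$$
Z(t)\le(1-c_1)y+c_1\nu\le y-c_1\nu.
$$
At all other times the right-hand side of \eqref{eq:Z} is at most $-1$. Thus $Z$ has no upward jumps, and it decreases at rate at least $1/G(k)$ whenever it exceeds $y-c_1\nu$. It follows that $Z\le y-c_1\nu$ after the time $t_1+G(k)$. Since $\pi(v<\lambda k)\le Z+G(\lambda k)/G(k)$, we obtain \eqref{eq:step}.

Start with $y=1$ and $t_1=-\tau$, and apply \eqref{eq:step} at the levels $k,\lambda k,\lambda^2k,\ldots$. After at most $\lceil2/(c_1\nu)\rceil$ steps we reach a level $k'$ with $\pi(v(t)<k')\le2\nu$, and hence $[v(t)<k']_{B_R}\le\nu_0$. If the initial $k$ is small enough, then by \eqref{eq:Gfast} the total waiting time is at most $\tau/2$, and also $(k')^{\gamma_1}R^p\le\tau/2$. It remains to apply Lemma \ref{lem:DG}(i) in $(-(k')^{\gamma_1}R^p,0)\times B_R$.
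\end{proof}

For $\beta(u)=|u|^{q-1}u$, the nonlinearities produced by \eqref{eq:scale} are
$$
b_m(s)=\frac{\beta(m+s)-\beta(m)}{\beta(m+1)-\beta(m)},\qquad m\in\bR.
$$
Together with their limit $b_\infty(s)=s$ as $|m|\to\infty$, they form a compact set $\mathcal B\subset C([0,1])$.

\begin{proposition}\label{prop:loc}
Suppose that \eqref{eq:exc} fails. There are $T,R,\eps_*>0$ and $\eta\in(0,1/2]$, depending only on $d,p,q,\delta$, such that every normalized solution in $(-T,0)\times B_R$ with $b\in\mathcal B$ satisfies
\begin{equation}\label{eq:osc}
v\ge\eta\ \text{ in }(-\eta,0)\times B_\eta\qquad\text{or}\qquad v\le1-\eta\ \text{ in }(-\eta,0)\times B_\eta.
\end{equation}
\end{proposition}

\begin{proof}
By compactness, it suffices to find constants that work in a neighborhood of each $b_m\in\mathcal B$. The functions $b_m$ and $\bar b_m$ are comparable on $[0,1]$ to $s^\gamma$ and $s^{\bar\gamma}$. Here $(\gamma,\bar\gamma)$ is $(q,1)$ if $m=0$, is $(1,q)$ if $m=-1$, and is $(1,1)$ otherwise. Consequently, there is $c_0=c_0(m,q)$ such that, for any $\eps_*$, all $b$ close enough to $b_m$ have order $\gamma$ and the corresponding $\bar b$ have order $\bar\gamma$.

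By \eqref{eq:b}, there is one $\nu_0$ for which Lemma \ref{lem:DG}(i) applies to both $v$ and $\bar v$ with $k=1/2$ and $\tau=\rho=1$. Since \eqref{eq:exc} fails, one of the following three cases occurs, after exchanging $v$ and $\bar v$ if necessary. In each case $T$ and $R$ are taken large enough to contain the cylinders used.

\emph{Case 1: $p-1\le\gamma\le q_*$.} Let $Q=(-1,0)\times B_1$. If $[\bar v<1/2]_Q\le\nu_0$, then Lemma \ref{lem:DG}(i) for $\bar v$ gives \eqref{eq:osc}. Otherwise $[v(S)\ge1/2]_{B_1}\ge\nu_0/2$ for a set of $S\in(-1,-\nu_0/2)$ of positive measure. Lemma \ref{lem:mass} then gives \eqref{eq:slice} on $(-\nu_0/2,0)$, and Lemma \ref{lem:pos} gives \eqref{eq:osc}.

\emph{Case 2: $\gamma,\bar\gamma>q_*$.} Let $\tau$ be the smaller of the two times given by Lemma \ref{lem:mass} for $\gamma$ and $\bar\gamma$, with $\nu=1/2$. At each time $S\in(-\tau,-\tau/2)$, one of $v,\bar v$ is at least $1/2$ on half of $B_1$. Apply Lemmas \ref{lem:mass} and \ref{lem:pos} to that function, for a non-exceptional $S$.

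\emph{Case 3: $\gamma,\bar\gamma<p-1$.} Take the constants of Lemma \ref{lem:mass} for $\bar\gamma$ and $\nu=\nu_0$, and then $\tau_0$ from Lemma \ref{lem:pos}. Fix an integer $T>\tau_0+2$, and let $Q_i=(-i-1,-i)\times B_1$ for $0\le i<T$.

Suppose that $[v<1/2]_{Q_i}>\nu_0$ for every $i$. Then each of these unit intervals contains a set of times $S$ of positive measure with $[\bar v(S)\ge1/2]_{B_1}\ge\nu_0$. By Lemma \ref{lem:mass}, $\bar v$ satisfies \eqref{eq:slice} on $(-T+1,0)$, and Lemma \ref{lem:pos} applies.

Suppose instead that $[v<1/2]_{Q_i}\le\nu_0$ for some $i$. Then $v\ge1/4$ in $(-i-1/2,-i)\times B_{1/2}$ by Lemma \ref{lem:DG}(i). We have $b(k)k^{1-p}\ge c_0k^{\gamma-p+1}$, and the right-hand side tends to infinity as $k\to0$. For a small $k$, Lemma \ref{lem:DG}(ii) therefore gives $v\ge k/2$ in $(-i-1/2,0)\times B_{1/4}$.
\end{proof}

\section{Oscillation estimates for equations with non-local time derivative}\label{sec5}

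In this section $\alpha\in(0,1)$, and $b$ is only required to satisfy Assumption \ref{ass}. Let $\nu_0$ be the constant of Lemma \ref{lem:DG} for $\Lambda=2$.

\subsection{Positivity at an earlier time}

\begin{lemma}\label{lem:early}
There are $\Theta,k_1,\tau_1,\eps_*>0$, depending only on $d,p,\alpha,\delta,K$, with the following property. If a normalized solution in $(-4\Theta,0)\times B_2$ satisfies
\begin{equation}\label{eq:half}
[v\ge1/2]_{(-4\Theta,-3\Theta)\times B_1}\ge1/2,
\end{equation}
then $v\ge k_1$ in $I\times B_{1/2}$ for some interval $I\subset(-3\Theta,-2\Theta)$ with $|I|\ge\tau_1$.
\end{lemma}

\begin{proof}
Let $M\ge8$ be a constant to be chosen. Define $k$, $\eps$, and $\Theta$ by
$$
Kk^{1/K}=M^{-p},\qquad\eps=k/M,\qquad\Theta^\alpha=k^{1-p}/M.
$$
With the notation \eqref{eq:hl}, it follows from \eqref{eq:b} that
\begin{equation}\label{eq:Theta}
G(k)\le b(k)\eps^{1-p}\le\Theta^\alpha.
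\end{equation}
Put $S=-3\Theta$ and $Q=(-3\Theta,-2\Theta)\times B_1$. By \eqref{eq:log} and \eqref{eq:Theta},
\begin{equation}\label{eq:bdd}
\big(|D(\ell(v))|^p+g_Sh(v)\big)_Q\le N,
\end{equation}
where $N$ is independent of $M$.

Let $E$ be the set of $x\in B_1$ for which $v(s,x)\ge1/2$ during at least a quarter of the interval $(-4\Theta,-3\Theta)$. By \eqref{eq:half}, $|E|\ge|B_1|/4$. For $(t,x)\in Q$ with $x\in E$,
$$
g_S(t,x)\ge N^{-1}\Theta^{-\alpha}=N^{-1}Mk^{p-1}.
$$
Moreover, $h(v)\ge N^{-1}k^{1-p}$ where $v<k/2$. Hence \eqref{eq:bdd} implies
$$
|\{(t,x)\in Q:x\in E,\ v(t,x)<k/2\}|\le NM^{-1}|Q|.
$$
It follows that $[v(t)\ge k/2]_{B_1}\ge1/8$ for all $t\in(-3\Theta,-2\Theta)$ outside a set of measure at most $N\Theta/M$. At those times we use \eqref{eq:poi}. Together with \eqref{eq:bdd}, this gives
$$
[v<\eps]_Q\le NM^{-1}+N\log^{-p}(M/4).
$$
Fix $M$ so that the right-hand side is at most $\nu_0$.

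Let $\tau^\alpha=b(\eps)\eps^{1-p}$. Then $\tau\le\Theta$ by \eqref{eq:Theta}, and $\tau$ has a lower bound by \eqref{eq:b}. Divide $(-3\Theta,-2\Theta)$ into equal intervals with length in $[\tau,2\tau]$. For one of them, say $I'$, we have $[v<\eps]_{I'\times B_1}\le\nu_0$. By Lemma \ref{lem:DG}(i), $v\ge\eps/2$ in $I\times B_{1/2}$, where $I$ is the later half of $I'$.
\end{proof}

\subsection{Positivity at the top of the cylinder}

\begin{lemma}\label{lem:top}
Let $\Theta,g_*>0$. There are $\eta,\eps_*>0$, depending only on $d,p,\alpha,\delta,K,\Theta,g_*$, with the following property. If a normalized solution in $(-\Theta,0)\times B_1$ satisfies $g_{-\Theta}\ge g_*$ in $(-\Theta,0)\times B_{1/2}$, then $v\ge\eta$ in $(-\eta,0)\times B_\eta$.
\end{lemma}

\begin{proof}
For $\lambda>0$ and $\eps\in(0,1/2)$, define
$$
\rho^p=\eps^{p-1}/\lambda,\qquad\tau^\alpha=b(\eps)/\lambda,\qquad Q=(-\tau,0)\times B_\rho.
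$$
Once $\lambda$ is fixed, \eqref{eq:b} allows us to choose $\eps$ so that $\rho\le1/2$ and $\tau\le\Theta$. Then $g_{-\tau}\ge g_{-\Theta}\ge g_*$ in $Q$.

Apply \eqref{eq:log} with $k=2\eps$. We have $h(v)\ge N^{-1}\eps^{1-p}$ where $v<\eps$, and $G(k)\le b(2\eps)\eps^{1-p}\le Nb(\eps)\eps^{1-p}$. Therefore
$$
g_*[v<\eps]_Q\le N\eps^{p-1}\rho^{-p}+N\tau^{-\alpha}b(\eps)\le N\lambda.
$$
Fix $\lambda$ so that $N\lambda\le\nu_0g_*$. Since $\tau^\alpha=b(\eps)\eps^{1-p}\rho^p$, Lemma \ref{lem:DG}(i) gives $v\ge\eps/2$ in $(-\tau/2,0)\times B_{\rho/2}$. By \eqref{eq:b}, $\tau$ has a lower bound independent of $b$.
\end{proof}

\subsection{Decay of oscillation}

\begin{proposition}\label{prop:non}
There are $T,R,\eps_*>0$ and $\eta\in(0,1/2]$, depending only on $d,p,\alpha,\delta,K$, such that every normalized solution in $(-T,0)\times B_R$ satisfies \eqref{eq:osc}.
\end{proposition}

\begin{proof}
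Take $T=4\Theta$ and $R=2$, with $\Theta$ from Lemma \ref{lem:early}. One of $v,\bar v$ satisfies \eqref{eq:half}, and we may assume that it is $v$. By Lemma \ref{lem:early} and \eqref{eq:b},
$$
g_{-\Theta}\ge c_\alpha K^{-1}k_1^K\,\tau_1(3\Theta)^{-1-\alpha}\quad\text{in }(-\Theta,0)\times B_{1/2}.
$$
Now apply Lemma \ref{lem:top}.
\end{proof}

\section{H\"older estimates and discontinuous solutions}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm1} and Theorem \ref{thm2}{\rm(i)}]
Translate a given point of $\mathcal D$ to the origin. From now on $T,R,\eta,\eps_*$ are the constants of Proposition \ref{prop:non} if $\alpha<1$, and of Proposition \ref{prop:loc} if $\alpha=1$. Let $L\ge2T$ be large and $\lambda>0$ be small, with $2^{p-1}\lambda^p\le1/2$. Put
$$
\omega_j=(1-\eta)^j|J|,\qquad r_j=\lambda^jr_0.
$$
We construct nested intervals $J=J_0\supset J_1\supset\cdots$ with $|J_j|=\omega_j$ such that
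\begin{equation}\label{eq:ind}
u\in J_j\ \text{ in }Q_j=(-Ls_j,0)\times B_{Rr_j},\qquad\text{where }s_j^\alpha=\beta[J_j]\,\omega_j^{1-p}r_j^p.
\end{equation}
For any such intervals, Assumption \ref{ass} gives
\begin{equation}\label{eq:ratio}
N^{-1}\lambda^p\le(s_{j+1}/s_j)^\alpha\le2^{p-1}\lambda^p.
\end{equation}
Choose $r_0$ so small that $Q_0$ is compactly contained in the domain of the equation and $\omega_0^{1-p}r_0^p\|f\|_{L_\infty}\le\eps_*/2$. The numbers $\omega_j^{1-p}r_j^p$ decrease at least by the factor $1/2$ at each step. Clearly \eqref{eq:ind} holds for $j=0$.

Suppose that $J_0,\ldots,J_j$ have been found. Let $u_j=u$ for $t>-Ls_j$, and $u_j=\min J_j$ otherwise. In $(-Ls_j/2,0)\times B_{Rr_j}$, the function $u_j$ solves the same equation with $f+f_j$ in place of $f$. Here $f_j=0$ if $\alpha=1$, and otherwise
$$
f_j(t,x)=c_\alpha\int_{-\infty}^{-Ls_j}\frac{\beta(u(s,x))-\beta(\min J_j)}{(t-s)^{1+\alpha}}\,ds.
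$$
Set $s_{-1}=\infty$ and $J_{-1}=J$. For $0\le i\le j$ and $s\in(-Ls_{i-1},-Ls_i)$, the numerator is bounded in absolute value by $\beta[J_{i-1}]\le N\beta[J_i]$. Also $t-s\ge|s|/2$. Hence
$$
|f_j|\le N\sum_{i=0}^j\beta[J_i](Ls_i)^{-\alpha}=NL^{-\alpha}\sum_{i=0}^j\omega_i^{p-1}r_i^{-p}\le N_2L^{-\alpha}\omega_j^{p-1}r_j^{-p},
$$
with $N_2$ independent of $j$, $L$, and $\lambda$. Fix $L$ so that $N_2L^{-\alpha}\le\eps_*/2$.

The scaling \eqref{eq:scale}, with $J'=J_j$ and $r=r_j$, turns $u_j$ into a normalized solution in $(-T,0)\times B_R$. By \eqref{eq:osc}, there is an interval $J_{j+1}\subset J_j$ of length $\omega_{j+1}$ which contains the values of $u$ in $(-\eta s_j,0)\times B_{\eta r_j}$. By \eqref{eq:ratio}, we can fix $\lambda$, independently of $j$, so that this cylinder contains $Q_{j+1}$. This completes the induction.

By \eqref{eq:ratio}, both $r_j$ and $s_j$ are bounded below by geometric sequences whose ratios depend only on the structural constants. Thus the essential oscillation of $u$ on $(-r,0)\times B_r$ is at most $Nr^\sigma$ for small $r$. This bound is uniform over the points of a neighborhood of $\mathcal D$, and \eqref{eq:holder} follows.
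\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(ii)} and {\rm(iii)}]
Let $\gamma=\max\{1,q\}>q_*$ and $\bar\gamma=\min\{1,q\}<p-1$. In particular, $p<d$. If $q>1$, put $u=v$ and $b(s)=s^q$. If $q<1$, put $u=1-v$ and $b(s)=1-(1-s)^q$. In both cases
$$
b'(s)=qs^{\gamma-1}(1-s)^{\bar\gamma-1},
$$
and the equation for $u$ is equivalent to
\begin{equation}\label{eq:ex}
\partial_tb(v)=\Div(a|Dv|^{p-2}Dv).
\end{equation}
Define
$$
n=\frac{d-p}{p-1},\qquad m=\frac p{p-1-\bar\gamma}>1,\qquad U(y)=(1+y^m)^{-n/m}.
$$
For $t<0$, let $y=|x|(-t)^{-1/p}$ and $v=U(y)$. For $t\ge0$, let $v=0$ and $a=1$.

If $a=a(y)$ for $t<0$, then \eqref{eq:ex} holds for $t<0$ and $x\ne0$ exactly when
\begin{equation}\label{eq:ode}
\big(ay^{d-1}|U'|^{p-1}\big)'=p^{-1}y^db'(U)|U'|.
\end{equation}
We therefore define
$$
a(y)=\frac{\Phi(y)}{y^{d-1}|U'(y)|^{p-1}},\qquad\Phi(y)=\frac1p\int_0^yz^db'(U(z))|U'(z)|\,dz.
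$$
The function $a$ is continuous and positive on $(0,\infty)$. Near $y=0$, the numerator is comparable to $y^{d+m\bar\gamma}$ and the denominator to $y^{d-p+m(p-1)}$. These exponents agree by the choice of $m$. As $y\to\infty$, the denominator tends to $n^{p-1}$. The integrand in $\Phi$ is then comparable to $z^{d-n\gamma-1}$, which is integrable at infinity because $\gamma>q_*=d/n$. Hence $a$ lies between two positive constants.

For $t<0$, the flux $a|Dv|^{p-2}Dv$ is continuous and $\partial_tb(v)$ is locally bounded. So \eqref{eq:ex} holds across $x=0$. Next,
$$
\int_{\bR^d}|Dv(t,x)|^p\,dx=N(-t)^{(d-p)/p}\int_0^\infty|U'|^py^{d-1}\,dy,
$$
and the last integral converges because $p(n+1)>d$. Finally, $b(v(t))\to0$ in $L_{1,\mathrm{loc}}$ as $t\uparrow0$, so \eqref{eq:ex} also holds across $t=0$. In every cylinder $(-r,0)\times B_r$ the variable $y$ takes all positive values. The essential oscillation of $v$ there is therefore $1$. This proves (ii).

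In the setting of (iii), we have $\bar\gamma=1$ and $m=p/(p-2)$, and the given value of $q$ is $(d+m)/n>q_*$. Using $(n+m)(p-1)=d+m=nq$, we find
$$
y^{d-1}|U'|^{p-1}=n^{p-1}\Big(\frac{y^m}{1+y^m}\Big)^{(d+m)/m},\qquad\Phi(y)=\frac1p\Big(\frac{y^m}{1+y^m}\Big)^{(d+m)/m}.
$$
Thus $a\equiv p^{-1}n^{1-p}$ for $t<0$, and a dilation in $t$ makes $a\equiv1$. The choice $d=4$, $p=3$ gives the example in the introduction.
\end{proof}

\begin{remark}
Theorem \ref{thm1} does not extend to $\alpha=1$ even when the spatial operator is the Laplacian. Let $d\ge3$, $p=2$, $n=d-2$, and $U(y)=(1+y^4)^{-n/4}$. Then \eqref{eq:ode} holds with $a\equiv1$ and
$$
b'(s)=2(d+2)s^{6/n}(1-s^{4/n})^{-1/2}.
$$
This $b$ satisfies Assumption \ref{ass} on $[0,1]$. As above, $\partial_tb(v)=\Delta v$ has a bounded discontinuous weak solution. By contrast, every bounded weak solution of $\partial_t^\alpha b(v)=\Delta v$ with $\alpha<1$ is locally H\"older continuous.
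\end{remark}

\end{document}
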